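\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[numbers,square,sort&compress]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\gb}{\bar\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Par}{\operatorname{Par}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large The critical open XXZ chain with generic boundary fields:\\[4pt]
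surface energy and complete conformal spectrum}

\vspace{30pt}
{\bf Abstract}\\[12pt]
\parbox{14cm}{\small
We determine the whole low-energy spectrum of the homogeneous open spin-1/2 XXZ chain of large length $N$, for every anisotropy $-1<\Delta<1$ and for arbitrary real boundary fields with non-zero transverse components. No constraint relates the two boundaries. We prove the formula for the surface energy, and we prove that at order $1/N$ the levels converge, with their multiplicities, to the spectrum of the compact free boson with two Neumann boundaries. The limit depends on the fields only through the angle between their transverse components. No hypothesis on Bethe roots is made. We replace the inhomogeneous Baxter equation by a homogeneous equation for a vector of two polynomials, control all its low-energy solutions by a trace formula and a maximum principle, and count the states by deformation to the free fermion point.}
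\end{center}

\tableofcontents

\section{Introduction}

The open XXZ chain with arbitrary fields at its two ends,
\begin{equation}\label{H}
H=\sum_{j=1}^{N-1}\big(\sigma_j^x\sigma_{j+1}^x+\sigma_j^y\sigma_{j+1}^y+\Delta\,\sigma_j^z\sigma_{j+1}^z\big)+\bh_-\cdot\boldsymbol\sigma_1+\bh_+\cdot\boldsymbol\sigma_N ,
\end{equation}
is integrable \cite{Skl88,deVG93,GhoZ94}, but it has been hard to extract its physics from the exact solution. Transverse fields break the conservation of the magnetization, and ordinary Bethe equations are available when the two boundaries obey a constraint \cite{Nep04,CaoLSW03}. For unconstrained fields, Cao, Yang, Shi and Wang \cite{CaoYSW13} proposed $T$-$Q$ equations with an inhomogeneous term. Starting from separation of variables \cite{Nic12,FalKN14}, Kitanine, Maillet and Niccoli \cite{KitMN14} proved that an equation of this type describes the entire spectrum of the generically inhomogeneous chain. The main purpose of such a description is to reach the homogeneous chain of large length. Here the inhomogeneous term is an obstacle: the Bethe equations have three terms, so the usual analysis by counting functions does not apply.

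In the critical regime $\Delta=\cos\ga$, $0<\ga<\pi$, there are precise expectations. Affleck \cite{Aff98} argued by bosonization that any transverse edge field drives the boundary to the Neumann fixed point of a free boson. Ahn and Nepomechie \cite{AhnN04} computed the surface and Casimir energies under the boundary constraint, extending the calculations of \cite{AlcBBBQ87,HamQB87} for longitudinal fields. The surface energy for unconstrained fields was then derived at roots of unity \cite{MurNS07}, along special sequences of anisotropies \cite{LiCYSW14}, from the quantum transfer matrix \cite{PozR18}, and from the zeros of the transfer matrix eigenvalue \cite{QiaCYSW21}. These derivations rely on patterns of roots or zeros which are assumed or observed numerically. The free fermion point $\Delta=0$ is solved exactly \cite{BilW99,Bil00,QiaSCYW26}.

The rigorous results on the interacting critical model concern other geometries. They include the condensation of Bethe roots for periodic boundary conditions \cite{Koz18,DumKKMT22}, and the recent proofs that the six-vertex height function converges to the Gaussian free field, in the plane \cite{DumKLM26,OAI26} and in domains with prescribed boundary heights \cite{AveDHLM26}. The boundaries of \eqref{H} do not conserve arrows, and in general they carry complex weights. To our knowledge, neither the surface energy nor any level of order $1/N$ has been established for generic fields and $\Delta\neq0$.

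In this article we prove the predictions for all $0<\ga<\pi$ and for the whole low-lying spectrum. Suppose that both fields have a non-zero transverse component, with azimuths $\varphi_\pm$, and put $\theta=\varphi_+-\varphi_-+(N-1)\pi$. We show that the eigenvalues of $H$ within $O(1/N)$ of the lowest one are exactly
\begin{equation}\label{main-formula}
E=Ne_b+e_s(\bh_-)+e_s(\bh_+)+\frac{\pi v_F}{N}\left(\frac{(\theta+2\pi n)^2}{4\pi(\pi-\ga)}+k-\frac1{24}+o(1)\right),\qquad n\in\Z,\ k\in\Z_{\ge0},
\end{equation}
and that the pair $(n,k)$ occurs as many times as there are partitions of $k$. The constants $e_b$, $e_s$ and $v_F$ are given in \eqref{constants}, and the precise statement is Theorem \ref{main}.

We do not construct particular states. We start from an arbitrary eigenstate of low energy and show that it must have a conformal limit. The first tool is a homogeneous Baxter equation for generic boundaries, which addresses the question raised at the end of \cite{KitMN14}. We obtain it by removing apparent singularities, a standard operation on difference equations \cite{Bor04,Rai13}. Non-polynomial $Q$-functions were considered earlier in \cite{FraSW08,LazP14}, outside the regime $|\Delta|<1$. We also use the idea of inversion relations \cite{Str79} and a trace formula of the type of \cite{ZakF71}. The limiting equations are essentially those of Bazhanov, Lukyanov and Zamolodchikov \cite{BazLZ97}. Our sum rule is a version, valid for any root configuration, of the dilogarithm computations of \cite{KluBP91,DesV97}.

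The plan is as follows. Section 2 fixes the notation and recalls the properties of the transfer matrix that we need. Section 3 derives the homogeneous Baxter equation. Section 4 proves a priori estimates for all low-energy states. Section 5 takes the scaling limit and shows that every limiting energy has the form \eqref{main-formula}. Section 6 computes the multiplicities and completes the proof. Section 7 compares the result with earlier predictions.

\section{The open XXZ chain and its transfer matrix}

\subsection{Parameters and rescaled levels}

We write $\eta=i\ga$, $\gb=\pi-\ga$ and $\bh_\pm=(h_\pm^\perp\cos\varphi_\pm,h_\pm^\perp\sin\varphi_\pm,h_\pm^z)$. The spectrum of $H$ depends only on $N\ge2$, on $\theta=\varphi_+-\varphi_-+(N-1)\pi$ modulo $2\pi$, and on
\[
\bs=(\ga,h_\pm^\perp,h_\pm^z)\in\mathcal S=(0,\pi)\times(0,\infty)^2\times\R^2 .
\]
Let
\[
w(\la)=1+\frac{\sinh^2\la}{\sin^2\ga},\qquad
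w_{\bh}(\la)=\cosh\la\left(1+\frac{(h^z\tanh\la)^2+(h^\perp\sinh\la)^2}{\sin^2\ga}\right)\sqrt{\frac{w(\la)}{w(2\la)}},
\]
and
\begin{equation}\label{constants}
e_b=-\cos\ga-\frac{2\sin\ga}{\ga}\int_0^\infty\!\frac{d\log w(x)}{\sinh(\pi x/\ga)},\quad
e_s(\bh)=-\frac{\sin\ga}{\ga}\int_0^\infty\!\frac{d\log w_\bh(x)}{\sinh(\pi x/\ga)},\quad
v_F=\frac{2\pi\sin\ga}{\ga}.
\end{equation}
The \emph{levels} $\eps_0\le\eps_1\le\cdots$ are the eigenvalues, repeated according to multiplicity, of
\begin{equation}
\mathcal L=\frac{N}{\pi v_F}\big(H-Ne_b-e_s(\bh_-)-e_s(\bh_+)\big).
\end{equation}
We shall compare them with the parabolas
\begin{equation}
\Lambda_k(p)=\frac{p^2}{4\pi\gb}+k-\frac1{24},\qquad k\in\Z .
\end{equation}

\subsection{Known properties of the transfer matrix}

Let $R(u)$ be the six-vertex $R$-matrix with weights $\sinh(u+\eta)$, $\sinh u$, $\sinh\eta$, and let
\[
K(u;\bh)=\cosh u+\frac{\sinh u}{\sinh\eta}\big(h^z\sigma^z+(h^x\sigma^x+h^y\sigma^y)\cosh u\big).
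\]
With $u=\la-\eta/2$, the transfer matrix is
\[
\mathcal T(\la)=\tr_0\big\{K_0(u+\eta;\bh_+)\,R_{0N}(u)\cdots R_{01}(u)\,K_0(u;\bh_-)\,R_{01}(u)\cdots R_{0N}(u)\big\}.
\]
Choose $\alpha_\pm\in(0,\pi/2]$ and $\beta_\pm\in\R$ such that
\[
\sin(\alpha_-+i\beta_-)=\frac{\sin\ga+ih_-^z}{h_-^\perp},\qquad
\sin(\alpha_++i\beta_+)=\frac{\sin\ga+i(-1)^Nh_+^z}{h_+^\perp},
\]
and define
\begin{gather*}
g(\la)=\prod_{\pm}\frac{\sinh(u+i\alpha_\pm)\cosh(u+\beta_\pm)}{i\sin\alpha_\pm\cosh\beta_\pm},\qquad
\chi(\la)=\sinh2\la\,\sinh^{2N}\!\la,\\
\bA(\la)=\frac{g(\la)\,\chi(\la+\eta/2)}{\sinh2\la},\qquad
\nu(\la)=\cosh2\la+\cos\ga,\qquad \kappa=\frac{h_+^\perp h_-^\perp}{16\sin^2\ga}.
\end{gather*}

\begin{proposition}[\cite{Skl88,Nic12,CaoYSW13,FalKN14}]\label{known}
The operators $\mathcal T(\la)$ commute with each other and with $H$, and $\mathcal T(\la)^\dagger=\mathcal T(\bar\la)$. Every joint eigenvalue $\tau(\la)$ is a polynomial in $\cosh2\la$ and satisfies
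\begin{gather}
\lim_{\la\to+\infty}e^{-(2N+4)\la}\tau(\la)=(-4)^{-N}\,2\kappa\cos\theta,\qquad \tau(\eta/2)=\bA(\eta/2),\label{central1}\\
\tau\Big(\frac{\eta+i\pi}2\Big)=(-1)^{N+1}\bA\Big(\frac{\eta+i\pi}2\Big)=2(-1)^N\,\frac{h_+^zh_-^z}{\sin^2\ga}\,\cos^{2N+1}\ga,\label{central2}\\
\tau(\eta/2+\la)\,\tau(\eta/2-\la)=\bA(\eta/2+\la)\,\bA(\eta/2-\la)+O(\la^{2N+2}).\label{fusion}
\end{gather}
For $\ga\ne\pi/2$ the corresponding energy is
\begin{equation}\label{energy}
E=\sinh\eta\;\partial_\la\log(\tau/\nu)\big|_{\la=\eta/2}-N\cos\ga .
\end{equation}
\end{proposition}

These facts are collected, in other variables, in \cite[Section 2]{KitMN14}. The adjoint relation follows from $R(u)^\dagger=-R(-\bar u)$, $K(u)^\dagger=K(-\bar u)$ and evenness. For the chain with generic inhomogeneities $\xi_n$, the operator version of \eqref{fusion} holds without remainder at the points $\la=\pm\xi_n$. The difference of its two sides is even and also vanishes at $0$, so \eqref{fusion} follows on letting all $\xi_n\to0$.

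\section{A homogeneous Baxter equation for generic boundaries}

The \emph{degree} of a Laurent polynomial in $e^\la$ will mean the largest absolute value of an exponent that occurs in it.

\begin{theorem}\label{baxter}
Fix $N$ and $\bs\in\mathcal S$ with $\ga\neq\pi/2$. There is a finite subset of $\R/2\pi\Z$ such that the following holds for $\theta$ outside it. For every eigenvalue $\tau$ there are a row vector $P=(P_1,P_2)\neq0$ of Laurent polynomials of degree at most $N+1$, with $P(\la+i\pi)=(-1)^{N+1}P(\la)$, and a $2\times2$ matrix $\Omega(\la)$, such that
\begin{gather}
\tau(\la)P(\la)=\bA(\la)\,P(\la-\eta)\,\Omega(\eta-\la)+\bA(-\la)\,P(\la+\eta)\,\Omega(\la),\label{TQ}\\
P(\la)=P(-\la)\,\Omega(\la),\qquad \Omega(\la)\,\Omega(-\la)=1.\label{refl}
\end{gather}
The matrix $\widetilde\Omega(\la)=g(-\la)\Omega(\la)$ is a Laurent polynomial in $e^{2\la}$, and
\begin{equation}\label{Omega-inf}
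\lim_{\la\to\pm\infty}e^{\mp4\la}\,\widetilde\Omega(\la)=(-1)^N\kappa\,e^{\pm i\theta\sigma^z}.
\end{equation}
Its coefficients are bounded independently of $N$ and $\tau$ when $(\bs,\theta)$ stays in a compact subset of $\mathcal S\times(\R\setminus\pi\Z)$.
\end{theorem}

\begin{proof}
\emph{Construction of $P$.} Let $\mathcal P$ be the space of scalar Laurent polynomials $P$ of the stated parity such that
\begin{equation}\label{cong}
\tau(\la)P(\la)-\bA(\la)P(\eta-\la)=O(u^{2N+1}),\qquad u=\la-\eta/2 .
\end{equation}
It is a module over $\mathbb C[\cosh2u]$. Let $r(u)=(\tau(\la)/\bA(\la))^{1/2}$, with $r(0)=1$. By \eqref{fusion}, condition \eqref{cong} says that the odd function $r(u)P(\eta/2+u)-r(-u)P(\eta/2-u)$ is $O(u^{2N+1})$. These are $N$ linear conditions. So for $d\equiv N+1$ mod $2$, the elements of $\mathcal P$ of degree at most $d$ form a space of dimension at least $d+1-N$.

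Take $P_1\ne0$ in $\mathcal P$ of minimal degree $d_1\le N+1$, and put $d_2=2N+2-d_1$. By minimality, the only elements of $\mathcal P$ in $\mathbb C(\cosh 2u)P_1$ are the polynomial multiples of $P_1$. Those of degree at most $d_2$ form a space of dimension $N+2-d_1<d_2+1-N$. Hence there is $P_2\in\mathcal P$ of degree at most $d_2$ such that
\[
G(\la)=\begin{pmatrix}P_1(\la)&P_2(\la)\\P_1(\eta-\la)&P_2(\eta-\la)\end{pmatrix}
\]
has non-zero determinant. This determinant is odd in $u$, $i\pi$-periodic, of degree at most $2N+2$, and $O(u^{2N+1})$ by \eqref{cong}. It is therefore a constant multiple of $\chi(\la-\eta/2)$.

\emph{Construction of $\Omega$.} Put
\[
\Omega(\la)=G(\la+\eta)^{-1}\,\mathsf T(\la)\,G(\la),\qquad
\mathsf T(\la)=\begin{pmatrix}\tau(\la)/\bA(-\la)&-\bA(\la)/\bA(-\la)\\1&0\end{pmatrix}.
\]
Then $\det\Omega=g(\la)/g(-\la)$. From $G(\eta-\la)=\sigma^xG(\la)$ and $\sigma^x\mathsf T(-\la)\sigma^x=\mathsf T(\la)^{-1}$ we get $\Omega(-\la)=\Omega(\la)^{-1}$. The two rows of $G(\la+\eta)\Omega=\mathsf TG$ now give \eqref{TQ} and \eqref{refl}. Moreover
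\begin{equation}\label{adj}
\widetilde\Omega(-\la)=\operatorname{adj}\widetilde\Omega(\la),\qquad\det\widetilde\Omega(\la)=g(\la)g(-\la).
\end{equation}
By \eqref{central2} and the parity of $P_j$, the left side of \eqref{cong} also vanishes at $u=i\pi/2$. So the $j$-th column of $g(-\la)\mathsf TG$ is a Laurent polynomial, of degree at most $d_j+4$. The poles of $\widetilde\Omega$ are thus zeros of $\chi(\la+\eta/2)$. By \eqref{adj} they are also zeros of $\chi(\la-\eta/2)$. These two sets are disjoint because $\ga\neq\pi/2$. Hence $\widetilde\Omega$ is an $i\pi$-periodic Laurent polynomial, with $\deg\widetilde\Omega_{ij}\le4+d_j-d_i$.

\emph{The degrees are equal.} Write $g(\pm\la)\sim g_\pm e^{4\la}$ as $\la\to+\infty$. Then $g_+g_-=\kappa^2$, and by \eqref{central1} the eigenvalues of $\mathsf T(+\infty)$ are
\begin{equation}\label{eigT}
(-1)^N\kappa\,g_-^{-1}e^{(N+1)\eta}\,e^{\pm i\theta}.
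\end{equation}
The matrix $G(\la)\operatorname{diag}(e^{-d_j\la})$ has an invertible limit $G_\infty$, and
\[
\operatorname{diag}(e^{d_j\la})\,\Omega(\la)\operatorname{diag}(e^{-d_j\la})\longrightarrow\operatorname{diag}(e^{-d_j\eta})\,G_\infty^{-1}\,\mathsf T(+\infty)\,G_\infty .
\]
Suppose that $d_1\le N-1$. Then $\widetilde\Omega_{21}$ is odd and of degree at most $0$, so it vanishes. Therefore $e^{d_1\eta}\Omega_{11}(+\infty)$ is one of the numbers \eqref{eigT}, and $\widetilde\Omega_{11}(\la)\widetilde\Omega_{11}(-\la)=g(\la)g(-\la)$. The last equation does not involve $\theta$ and has finitely many solutions of degree at most $4$. So this case occurs for finitely many $\theta$. We exclude them, together with $0$ and $\pi$. Then $d_1=d_2=N+1$, and a constant change of the basis $P_1,P_2$ gives \eqref{Omega-inf}.

\emph{The uniform bound.} By \eqref{adj},
\[
\widetilde\Omega=n(\cosh2\la)+\sinh2\la\,(B_0+B_1\cosh2\la),\qquad B_1=4i(-1)^N\kappa\sin\theta\;\sigma^z,
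\]
where $n$ is a scalar polynomial of degree at most two and $\tr B_0=0$. The coefficient of degree two in $n$ is given by \eqref{Omega-inf}, while $n(1)^2=g(0)^2$ and $n(-1)^2=g(i\pi/2)^2$. So $n$ is bounded. The formula for $\det\widetilde\Omega$ then bounds $\tr B_0B_1$ and $\det B_0$. This bounds the diagonal entries of $B_0$ and the product of its off-diagonal entries. A diagonal change of basis makes both off-diagonal entries bounded.
\end{proof}

If a column vector $\Psi$ solves $\Psi(\la+\eta)=\Omega(\la)\Psi(\la)$, then $Q=P\Psi$ solves the scalar Baxter equation of \cite{KitMN14} without its inhomogeneous term. The non-polynomial part of $Q$ is thus governed by a system whose degree does not grow with $N$.

\section{A priori estimates for low-energy states}\label{sec4}

In this section and the next we consider a sequence of lengths $N\to\infty$, parameters converging to a point of $\mathcal S\times(\R\setminus\pi\Z)$, and joint eigenvalues $\tau$ whose levels $\eps$ are bounded above. For fixed $N$ the levels are continuous in the parameters. After a perturbation which changes $\eps$ by $o(1)$, we may therefore assume for each $N$ that $\ga\neq\pi/2$, that $\cos\theta\neq0$ and that Theorem \ref{baxter} applies. The limit of $\ga$ may still be $\pi/2$.

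We omit the index $N$, take $N$ large and pass to subsequences freely. Positive constants $c,C$ are independent of $N$. We write $\la=x+iy$ and
\[
\rho(x)=\frac1{2\ga\cosh(\pi x/\ga)},\qquad m(x)=\frac N{\cosh(\pi x/\ga)} .
\]

\subsection{The reference eigenvalue}

If $W$ is holomorphic and of at most linear growth in a strip around $\R$, then by the residue theorem $\rho*W$ continues beyond $|y|=\ga/2$ and
\begin{equation}\label{rho}
(\rho*W)(\la+\eta/2)+(\rho*W)(\la-\eta/2)=W(\la).
\end{equation}
Define
\[
b=e^{\rho*\log(w_{\bh_+}w_{\bh_-})},\qquad
\tau_0=(-1)^N\sin^{2N}\!\ga\;\nu\,b\,e^{2N\rho*\log w},\qquad t=\tau/\tau_0 .
\]
Then $\nu b=\kappa e^{\pm4\la}(1+O(e^{-|x|}))$ as $x\to\pm\infty$. Expanding the definition of $\bA$ and using \eqref{rho} gives
\begin{equation}\label{inversion}
\tau_0(\eta/2+\la)\,\tau_0(\eta/2-\la)=\bA(\eta/2+\la)\,\bA(\eta/2-\la).
\end{equation}
Formula \eqref{energy} applied to $\tau_0$ gives $Ne_b+e_s(\bh_-)+e_s(\bh_+)$. Thus $t$ is even, real on $\R$, and
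\begin{equation}\label{tnorm}
t(\eta/2)=1,\qquad \sinh\eta\;t'(\eta/2)=\pi v_F\,\eps/N,\qquad t(\pm\infty)=2\cos\theta .
\end{equation}
For real $u$ the matrix $R(u)/|\sinh(u+\eta)|$ is unitary, so $|\tau(x+\eta/2)|\le Ce^{4|x|}(w(x)\sin^2\ga)^N$. The maximum principle for $\nu t/b$ gives
\begin{equation}\label{tbound}
|t(\la)|\le Ce^{2|x|}/|\nu(\la)|,\qquad|y|\le\ga/2 .
\end{equation}

We need a second expression for $\tau_0$. For $y\notin\pi\Z$ put
\[
l(\la)=\log(1-e^{-2\la}),\qquad q(\la)=2\int_\R\rho(s)\,l(\la-s)\,ds,
\]
with the principal logarithm. These functions are $i\pi$-periodic, and
\[
q(x+i0)-q(x-i0)=j(x),\qquad j(\la)=4i\arctan e^{-\pi\la/\ga}.
\]
By \eqref{rho}, the function $D(\la)=q(\la)+q(\la+\eta)-2l(\la+\eta/2)$ vanishes for $0<y<\gb$. By the jump relation it equals $-j(\la)$ for $-\ga<y<0$, $x>0$. Since $w\sin^2\ga=\sinh(\la+\eta)\sinh(\la-\eta)$, on the real line we have $\tau_0=(-4)^{-N}e^{2N\la}\nu b\,e^{Nq(\la+\eta)+Nq(\la-\eta)}$. Using $D=0$ and analytic continuation,
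\begin{equation}\label{tau0}
\tau_0=(-4)^{-N}e^{2N\la}\,\nu b\,\exp N\big(2l(\la\pm\eta/2)+q(\la\mp\eta)-q(\la)\big)
\end{equation}
for $\pm y>0$, up to and slightly beyond $|y|=\ga/2$. Finally we set
\[
\fa(\la)=\exp N\big(D(\la)-D(\la-\eta)\big),\qquad\text{so that}\quad|\fa(\bar\la)|=|\fa(\la)|^{-1}.
\]

\begin{lemma}\label{small}
We have $\fa=e^{-Nj}$ for $|y|<\min(\ga,\gb)$, $x>0$, and $|\log|\fa||\le Cm(x)$ for $x\ge1$. On each closed substrip of $0<y<\min(\ga,\pi/2)$ we have $|\fa|\le e^{-cm(x)}$.
\end{lemma}

\begin{proof}
The first two claims follow from the values of $D$. By continuation,
\[
\fa=\left(\frac{1-ie^{-\pi\la/\ga}}{1+ie^{-\pi\la/\ga}}\right)^{2N}\qquad\text{for }0<y<\min(\ga,\gb),
\]
which gives the third claim there. It remains to treat $\lim\ga>\pi/2$. In that case
\[
-N^{-1}\log|\fa|=\re\big(2l(\la+\eta/2)+q(\la-\eta)\big)-\re\big(2l(\la-\eta/2)+q(\la+\eta)\big)
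\]
is superharmonic for $0<y<\pi/2$. It vanishes on both boundary lines and at infinity, so it is non-negative. For $\gb/2<y<\pi/2$ it dominates the Poisson integral of its values on $y=\gb/2$, and the claim follows.
\end{proof}

\subsection{A trace formula for the energy}

Fix $y_1\in(0,\ga/8)$ such that $\ga/2+2y_1<\pi/2$ and $\tau_0/\nu$ is holomorphic and zero-free on a neighbourhood of $|y|\le\ga/2+2y_1$. In this strip the only possible poles of $t$ are the zeros $\pm\la_*=\pm i\gb/2$ of $\nu$. If $\lim\ga<\pi/2$, we take $y_1$ small enough to avoid them and put $\hat t=t$. Otherwise we remove them by setting
\[
\hat t(\la)=t(\la)-\frac{(\nu t)(\la_*)}{\nu(\la)}\,\frac{\omega(\la)^2}{\omega(\la_*)^2},\qquad
\omega(\la)=\frac{\cosh(\pi\la/\ga)}{1+\cosh(\pi\la/\ga)} .
\]
By \eqref{central2} and \eqref{tau0}, $|(\nu t)(\la_*)|\le C|\fa(\la_*)|$. This is $O(e^{-cN})$ by Lemma \ref{small}, and it is also at most $(C|\cos\ga|)^{2N}$. As $|\omega(\la_*)|\ge c|\cos\ga|$, in all cases
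\begin{equation}\label{that}
|\hat t-t|\le Ce^{-cN}\cos^2\!\ga\;|\omega|^2/|\nu| .
\end{equation}
So \eqref{tnorm} and \eqref{tbound} hold for $\hat t$ too.

The variable $\zeta=N/\cosh(\pi\la/\ga)$ identifies the strip $|y|<\ga/2$, modulo $\la\to-\la$, with the half-plane $\re\zeta>0$. Write $\hat t(\la)=F(\zeta)$. Then $F$ is continuous on the closed half-plane, non-zero at $0$, and holomorphic at all its other boundary points. By \eqref{tnorm},
\begin{equation}\label{Finf}
F(\zeta)=1-2\pi\eps/\zeta+O(\zeta^{-2})\qquad(\zeta\to\infty,\ N\text{ fixed}).
\end{equation}
Let $\zeta_j$ be the zeros of $F$ in the open half-plane, and let
\[
S=1+\int_\R\log_+|F(is)|\,ds .
\]

\begin{lemma}\label{trace}
We have $S\le CN$, $\eps\ge-S$, and
\begin{equation}\label{L1}
\sum_j\re\zeta_j+\int_\R\big|\log|F(is)|\big|\,ds\le CS,\qquad
|\log F(\zeta)|\le\frac{CS}{\re\zeta}\quad\text{if }\re\zeta\ge CS .
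\end{equation}
\end{lemma}

\begin{proof}
The Poisson--Jensen formula reads
\begin{equation}\label{PJ}
F(\zeta)=\prod_j\frac{\zeta-\zeta_j}{\zeta+\bar\zeta_j}\;\exp\left(\frac1\pi\int_\R\frac{\log|F(is)|}{\zeta-is}\,ds\right).
\end{equation}
Comparison with \eqref{Finf} gives the trace formula
\[
2\pi\eps=2\sum_j\re\zeta_j-\frac1\pi\int_\R\log|F(is)|\,ds .
\]
Hence $\eps\ge-S$. Since $\eps$ is bounded above, the first bound in \eqref{L1} follows. The second then follows from \eqref{PJ}.

In a fixed disc around $0$, the function $\nu(\la+\frac\eta2)\nu(\la-\frac\eta2)\big(t(\la+\frac\eta2)t(\la-\frac\eta2)-1\big)$ is holomorphic and bounded by $C^N$. By \eqref{fusion} and \eqref{inversion} it vanishes to order $2N+2$. Also $|\nu(x+\eta/2)|^2\ge4(x^2+\cos^2\ga)$. The Schwarz lemma and \eqref{that} give $|\hat t(x+\eta/2)|^2\le1+Cx^2$ for small $x$. For the other $x$ this quantity is bounded, by \eqref{tbound}. As $|s|=N/|\sinh(\pi x/\ga)|$ on the boundary, we get $S\le CN$.
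\end{proof}

The rest of this section improves $S\le CN$ to $S\le C$.

\subsection{A maximum principle for the Baxter equation}

Put
\begin{gather*}
f(\la)=e^{-(N+1)\la-Nq(\la)}P(\la),\qquad v(\la)=x+\log\|f(\la)\|,\\
\Omega_-=(-1)^N\frac{e^{-\eta}\sinh(2\la+\eta)\,g(\la)}{\nu b\,\sinh2\la}\,\Omega(\eta-\la),\qquad
\Omega_+=(-1)^N\frac{e^{\eta}\sinh(2\la-\eta)\,g(-\la)}{\nu b\,\sinh2\la}\,\Omega(\la),
\end{gather*}
with the Euclidean norm. By \eqref{tau0}, equation \eqref{TQ} becomes
\begin{equation}\label{normTQ}
t(\la)f(\la)=f(\la\mp\eta)\,\Omega_\mp(\la)+\fa(\la)^{\pm1}f(\la\pm\eta)\,\Omega_\pm(\la),\qquad0<\pm y\le\ga/2+2y_1 .
\end{equation}
We shall use the following facts.
\begin{itemize}
\item[(i)] By \eqref{inversion}, $\Omega_+(\la-\eta/2)\Omega_-(\la+\eta/2)=1$. By Theorem \ref{baxter}, the matrices $\Omega_\pm$ are unitary up to $O(e^{-|x|})$ for large $|x|$, and tend to $e^{\pm i\theta\sigma^z}$ as $x\to+\infty$. Their denominators have a bounded number of zeros, all in a bounded region.
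\item[(ii)] The function $v$ is $i\pi$-periodic and subharmonic for $y\notin\pi\Z$. Near $\R$ its Laplacian is at least $-4\pi N\rho(x)\delta(y)$. For fixed $N$, $v-|x|$ is bounded above. As $x+\re q$ is even, \eqref{refl} gives $v(-\la)=v(\la)+O(1)$ for $|x|\ge C$.
\item[(iii)] Given $x_1\ge0$, split $q=q_<+q_>$ into the contributions of $s<x_1$ and $s>x_1$. For $x>x_1$ we have $|Nq_>|\le Cm(x_1)$. On this domain, viewed as a disc in the variable $e^{-2\la}$, the function $fe^{Nq_>}$ is holomorphic.
\end{itemize}

Let $y_*=\min(\ga,\gb)/4$. By Lemma \ref{small}, $|\fa|\le e^{-c_1m(x)}$ for $y_*\le y\le\ga/2+2y_1$, with some $c_1>0$. For $y_0\le y_*$, the Green potential of $4\pi N\rho(x)\delta(y)$ in the strip $|y|<y_0$ is at most $C_1y_0m(x)$, with $C_1$ independent of $y_0$. We fix $y_0\in(0,y_*)$ with $C_1y_0\le c_1/2$, such that the lines $y=\pm y_0$ stay away from the zeros of the denominators in (i). The last requirement excludes finitely many values. Let
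\[
\Sigma=\{y_0\le y\le\pi-y_0\},\qquad Y(\la)=\hat t(\la+\eta/2)\,\hat t(\la-\eta/2)-1 .
\]

\begin{proposition}\label{maxpr}
There is $C_0$ with the following property. Suppose that $X\ge C_0$, that $B:=m(X)\ge C_0$, and that
\begin{equation}\label{hyp}
\log|\hat t(x\pm iy_0)|\ge-Be^{|x|-X}\qquad\text{for }|x|\le X .
\end{equation}
Then, after multiplying $P$ by a scalar and with constants independent of $X$ and $B$:
\begin{itemize}
\item[(a)] $v\le CB(1+|x-X|)$ on $\Sigma$, and $v\le CB(1+|x-X|)+c_1m(x)/2$ everywhere;
\item[(b)] $v\ge-CB$ at some point with $|x-X|\le C$;
\item[(c)] $|Y(\la)|\le e^{-cm(x)}$ whenever $|y|\le y_1$ and $m(x)\ge CB$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Proof of (a).} Let $V(x)=\max_\pm v(x\pm iy_0)$. Inside $\Sigma$ we have $v(x+iy)\le(\Pi_y*V)(x)$, where $\Pi_y=\Pi_{\pi-y}$ is the sum of the Poisson kernels of the two sides. It is a positive even probability density, and it is $O(e^{-|x|})$. With $\langle x\rangle=(1+x^2)^{1/2}$, introduce the weight
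\[
\psi(x)=\langle x\rangle+\sum_\pm\big(\langle x\pm X\rangle^{-1}-|x\pm X|\big).
\]
It is even and uniformly Lipschitz, and $\psi'\le-1$ on $(X,\infty)$. By (ii), $V+B\psi$ attains its maximum at some point $x_0$. Normalize $P$ so that this maximum equals $B\psi(X)$. Then $V(x)\le CB|x-X|$. The Poisson formula in $\Sigma$, and the Riesz decomposition in $|y|<y_0$, give (a).

\emph{Proof of (b).} We claim that $d:=X-|x_0|$ is less than a constant $R$. Suppose that $d\ge R$. For $\Pi=\Pi_{\ga\pm y_0}$, maximality gives
\[
(\Pi*V-V)(x_0)\le-B\,(\Pi*\psi-\psi)(x_0).
\]
Now $\Pi*\psi-\psi$ is the convolution of $\psi''$ with the kernel $\int_{|x|}^\infty(s-|x|)\Pi(s)ds$, which is positive and $O(e^{-|x|})$. The negative part of $\psi''$ has bounded mass and lies within distance $1$ of $\pm X$. For $R$ large it follows that
\[
(\Pi*\psi-\psi)(x_0)\ge c\langle x_0\rangle^{-3}+cd^{-3}.
\]
Evaluate \eqref{normTQ} at the point $x_0\pm iy_0$ which realizes $V(x_0)$, and divide by the norm of $f$ there. Using \eqref{hyp}, \eqref{that}, Lemma \ref{small} and $m(x_0)\ge Be^d/2$, we obtain
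\[
\exp(-Be^{-d})\le\exp\big(Ce^{-|x_0|}-cB\langle x_0\rangle^{-3}-cBd^{-3}\big)+C\exp(-cBe^{d}).
\]
For $C_0$ and $R$ large this implies $1\le\exp(-cd^{-3}/2)+C\exp(-ce^d/2)$, which is false for $R$ large. The claim is proved.

If $X-R\le|x_0|\le X$, then $V(x_0)\ge-CB$, and (b) follows by the symmetry in (ii). If $|x_0|>X$, then $V(x_0)\ge|x_0|-X$. By the symmetry, $\log\|f\|\ge-X-C$ at some point with $x>X$. The maximum principle in the disc $x\ge X$, applied as in (iii) with $x_1=X-1$, gives a point with $x=X$ and $v\ge-CB$.

\emph{Proof of (c).} We first bound $v$ from below in the mean. By (iii), on any fixed region $|x-X|\le C$ the function $v$ is subharmonic up to an error $O(B)$. By (a), (b) and Harnack's inequality, there is a point $\la_1$ close to $X+i\pi/2$ with $v(\la_1)\ge-CB$. For a large constant $C'$, the function
\[
U=C'B\cosh(x-X)\sin y-v
\]
is non-negative and superharmonic on $\Sigma$. We have $-v\le U$ and $U(\la_1)\le CB$. The Green function of $\Sigma$ decays at the rate $\varkappa=\pi/(\pi-2y_0)$. So the Riesz representation of $U$ gives, for discs of fixed radius in a closed substrip of the interior of $\Sigma$,
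\begin{equation}\label{harnack}
\text{mean of $U$ over the disc centred at $\la$}\ \le\ Ce^{\varkappa|x-X|}\,U(\la_1).
\end{equation}
The essential point is that $\varkappa<\pi/\ga$.

Now let $|y|\le2y_1$, and let the superscripts $\pm$ denote evaluation at $\la\pm\eta/2$. Define the remainders $r_\pm=\hat t^\pm f^\pm-f^\mp\Omega_\mp^\pm$. By (i),
\begin{equation}\label{Yid}
Yf^\pm=\hat t^\mp r_\pm+r_\mp\Omega_\mp^\pm .
\end{equation}
We take the upper sign for $y\ge0$ and the lower sign for $y\le0$, so that \eqref{tbound} applies to $\hat t^\mp$. The remainders are estimated by \eqref{normTQ}, \eqref{that} and (a). This gives
\[
\log|Y|\le-cm(x)+CB(1+|x-X|)+U(\la+\eta/2)+U(\la-\eta/2+i\pi)+\Theta(\la).
\]
Here $\Theta$ accounts for the denominators in (i). It has only logarithmic singularities, and its means over discs of radius $y_1$ are bounded. Since $\log|Y|$ is subharmonic, averaging over such discs and using \eqref{harnack} yields
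\[
\log|Y(\la)|\le-cm(x)+CBe^{\varkappa|x-X|},\qquad|y|\le y_1 .
\]
For $0\le x\le X$ we have $e^{\varkappa|x-X|}\le(2m(x)/B)^{\varkappa\ga/\pi}$, and the exponent is less than one. As $Y$ is even, (c) follows.
\end{proof}

\subsection{Localization at the conformal scale}

\begin{proposition}\label{local}
The quantities $S$ and $\eps$ are bounded, and the conclusions of Proposition \ref{maxpr} hold with $B$ independent of $N$. Moreover,
\begin{align}
\big|\log|F(is)|\big|&\le C/s^2&&\text{for }|s|\ge C,\label{tail}\\
|\log\hat t(\la)|&\le C/m(x)&&\text{for }|y|\le(\ga+y_1)/2,\ x\ge2,\ m(x)\ge C.\label{logt}
\end{align}
\end{proposition}

\begin{proof}
Whenever (c) holds, the Schwarz lemma gives $|Y(x)|\le Cx^2e^{-cN}$ for $|x|\le1$, because $Y$ is even and $Y(0)=0$. Since $|F(is)|^2=1+Y(x)$, we get $|\log|F(is)||\le C/s^2$ for $|s|\ge CB$, provided $B/N$ is small. For $|s|\le CB$ the function $F(is)$ is then bounded, by \eqref{tbound}. Therefore
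\begin{equation}\label{SB}
S\le CB .
\end{equation}

Suppose that $S\to\infty$ along a subsequence. By \eqref{PJ} and \eqref{L1}, the functions $F(S\zeta)$ converge along a further subsequence to a holomorphic function on $\re\zeta>0$ which is not identically zero. We may assume that $N/S$ converges in $(0,\infty]$. In the variable $\zeta/S$ the lines $y=\pm y_0$ then have limiting curves, which are disjoint for distinct $y_0$. We choose $y_0$ so that its curves avoid the zeros of the limit. By this choice and \eqref{L1}, for every $\delta>0$ there is $K_\delta$ such that
\[
\log|\hat t(x\pm iy_0)|\ge-K_\delta\,S/m(x)\qquad\text{if }m(x)\ge\delta S .
\]
Take $B=\delta S$. As $S\le CN$, for small $\delta$ the ratio $B/N$ is small and $X\ge C_0$. Since $S/m(x)\le2\delta^{-1}e^{|x|-X}$ and $B\to\infty$, condition \eqref{hyp} holds for large $N$. So \eqref{SB} gives $S\le C\delta S$, with $C$ independent of $\delta$. This is a contradiction.

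Thus $S$ is bounded, and so is $\eps$. By \eqref{L1}, condition \eqref{hyp} holds when $B$ is a large constant, and \eqref{tail} follows.

Where $m(x)$ is large, $\hat t$ has no zeros in $|y|\le\ga/2+y_1$. For $|y|\le\ga/2-y_1$ this follows from \eqref{L1}, and for the other $y$ from (c). So the $\zeta_j$ are bounded. Then \eqref{PJ}, \eqref{L1} and \eqref{tail} give $|\log|F(\zeta)||\le C/|\zeta|$ for $\re\zeta\ge0$, $|\zeta|\ge C$. By (c), the resulting bound $|\log|\hat t||\le C/m(x)$ extends to $|y|\le\ga/2+y_1$. Interior gradient estimates, together with \eqref{L1} on the real axis, give \eqref{logt}.
\end{proof}

\section{Scaling limit and quantization of the energy}

\subsection{The limiting Baxter equation}

Define $X_N$ by $2Ne^{-\pi X_N/\ga}=1$. It differs by a bounded amount from the $X$ of Proposition \ref{local}. From now on $\la=X_N+\mu$, $\mu=x+iy$ and $z=e^{-2\mu}$. The symbols $\ga$, $\theta$, $\eps$ denote limits along a subsequence, and we reuse the letters $t$ and $f$ for limiting functions. As $N\to\infty$,
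\[
\zeta\to e^{-\pi\mu/\ga},\qquad Nj\to J(\mu):=2ie^{-\pi\mu/\ga},\qquad\text{and}\quad J(\mu+i\ga)=-J(\mu).
\]
For $R>0$ put
\[
\Phi(\mu)=\frac1\ga\int_{-R}^\infty l(\mu-s)\,e^{-\pi s/\ga}\,ds\qquad(x>-R,\ 0<y<\pi).
\]
We continue $\Phi$ analytically to the half-plane $x>-R$. There $\Phi(\mu+i\pi)=\Phi(\mu)-J(\mu)$, and $\Phi\to0$ as $x\to+\infty$. The function $\sigma(\mu)=\Phi(\mu-i\ga)-\Phi(\mu+i\ga)$ is therefore holomorphic in $z$ and vanishes at $z=0$.

\begin{lemma}\label{limit}
After possibly replacing $\theta$ by $-\theta$, there are scalar functions $t$ and $f\not\equiv0$ with the following properties.
\begin{itemize}
\item[(a)] The function $t$ is holomorphic for $x\le-C$, $|y|\le\ga/2$, with $\log t=O(e^{\pi x/\ga})$, and
\begin{equation}\label{encontour}
\lim_{x\to-\infty}\int_{x-i\ga/2}^{x+i\ga/2}\log t\;dJ=-4\pi^2\eps .
\end{equation}
\item[(b)] The function $f$ is $i\pi$-periodic, holomorphic for $y\notin\pi\Z$, and $O(e^{C|x|})$ on $\Sigma$. For $x\le-C$ and $0<\pm y\le\ga/2$,
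\begin{equation}\label{limTQ}
t(\mu)f(\mu)=e^{\pm i\theta}f(\mu\mp i\ga)+r_\pm(\mu),
\end{equation}
where $r_\pm=O(\exp(-ce^{-\pi x/\ga}))$ if $|y|\ge y_0$, and $r_\pm=e^{\mp i\theta\mp J}f(\mu\pm i\ga)$ if $|y|\le y_*$.
\item[(c)] For every integer $R>0$, the function $Q=fe^\Phi$, defined for $0<y<\pi$, extends to a holomorphic function of $z$ in the disc $x>-R$. There is a function $T$, holomorphic in that disc, such that
\begin{equation}\label{limQ}
T(\mu)Q(\mu)=e^{i\theta}Q(\mu-i\ga)+e^{-i\theta+\sigma(\mu)}Q(\mu+i\ga),\qquad T|_{z=0}=2\cos\theta .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{logt}, $\hat t$ has a subsequential limit $t$ with the stated bound. At finite $N$, integrate $\log F$ clockwise over the right half of the circle $|\zeta|=\varrho$, and push the contour to infinity. By \eqref{Finf} and \eqref{tail} the result is $2\pi^2i\eps+O(1/\varrho)$, uniformly in $N$. As $dJ=2i\,d\zeta$ in the limit, this proves (a).

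Split $q$ as in (iii) with $x_1=X_N-R$, so that $Nq_>\to\Phi$. The vectors $Q_N=e^{X_N}fe^{Nq_>}$ are holomorphic in the disc. They are bounded there, by Proposition \ref{maxpr}(a) and the maximum principle. By a diagonal argument they converge for every $R$, and the limit is non-zero by Proposition \ref{maxpr}(b). The matrices $\Omega_\pm$ tend to $e^{\pm i\theta\sigma^z}$, so we can select a non-zero component. Now (b) follows from \eqref{normTQ}, Lemma \ref{small} and Proposition \ref{maxpr}(a).

On the whole disc, \eqref{TQ} can be written
\[
T_NQ_N=Q_N(\la-\eta)\,\Omega'_-+e^{\sigma_N}Q_N(\la+\eta)\,\Omega'_+ .
\]
Here the matrices $\Omega'_\pm=\kappa^{-1}e^{-4\la}\nu b\,\Omega_\pm$ are rational in $z$ and tend uniformly to $e^{\pm i\theta\sigma^z}$, and
\begin{align*}
T_N&=(-4)^N\kappa^{-1}e^{-(2N+4)\la}\,\tau(\la)\,\exp N\big(q_<(\la)-q_<(\la-\eta)-2l(\la+\eta/2)\big),\\
\sigma_N&=N\big(2l(\la-\eta/2)-2l(\la+\eta/2)+q_<(\la+\eta)-q_<(\la-\eta)\big).
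\end{align*}
Both functions are holomorphic in $z$, with values $2\cos\theta+o(1)$ and $0$ at $z=0$. By Lemma \ref{small}, $\re\sigma_N=\log|\fa|+O(1)$ is bounded. Near the real axis, $\sigma_N\to-J-\Phi(\mu+i\ga)+\Phi(\mu+i\gb)=\sigma$. So $T_NQ_N$ converges in the disc. Then $T_N$ converges away from the zeros of $Q$, and hence everywhere by the maximum principle. This proves (c).
\end{proof}

\subsection{Asymptotics on the bulk side}

We use the Ramis--Sibuya theorem and the decay of Gevrey-flat functions \cite[Chapter XI]{HsiS99}, in the following form. Let $\Psi(Z)$ be holomorphic and bounded near $0$ in a sector of opening larger than $2\pi$. Suppose that $\Psi(e^{2\pi i}Z)-\Psi(Z)=O(\exp(-c|Z|^{-k}))$ on the overlap, for some $k>0$. Then $\Psi$ has an asymptotic expansion in integer powers of $Z$ on closed subsectors. If this expansion is zero, then $\Psi=O(\exp(-c'|Z|^{-k}))$ on closed subsectors.

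\begin{lemma}\label{asym}
There are $p\in\theta+2\pi\Z$ and $f_0\neq0$ such that $f(\mu)=f_0\,e^{-p\mu/\gb}(1+o(1))$ as $x\to-\infty$, uniformly in $\Sigma$.
\end{lemma}

\begin{proof}
In the variable $Z=e^{2\pi\mu/\gb}$, the half-strip $x<-C$, $y_0<y<\gb+\ga/2$ is a sector of opening larger than $2\pi$. Its overlap is $y_0<y<\ga/2$. There $\log t=O(|Z|^k)$, with $k=\gb/2\ga$. Take the Cauchy integral of $\log t$ along a ray of the overlap, and continue it analytically across the ray. Its exponential is a function $\Gamma$ with $\Gamma(\mu+i\gb)=t(\mu)\Gamma(\mu)$, which has a finite non-zero limit as $Z\to0$ in closed subsectors.

Put $\Psi=Z^ne^{\theta\mu/\gb}f/\Gamma$, with an integer $n$ so large that $\Psi$ is bounded. Since $f(\mu-i\ga)=f(\mu+i\gb)$, equation \eqref{limTQ} shows that the theorem applies to $\Psi$.

If the expansion were zero, we would have $\log|f|\le-ce^{\pi|x|/\ga}$ in a half-strip. But $C\cosh x\sin y-\log|f|$ is non-negative and superharmonic on $\Sigma$. As in \eqref{harnack}, its means over discs are $O(e^{\varkappa|x|})$, and $\varkappa<\pi/\ga$. So the expansion is non-zero, and its first term gives the claim on a closed strip of width $\gb$.

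Finally, the two equations \eqref{limTQ} give $f(\mu+i\gb)=(e^{-i\theta}+o(1))f(\mu)$, up to a doubly exponentially small term, whenever $\mu$ and $\mu+i\gb$ both lie in $\Sigma$. This extends the claim to $\Sigma$.
\end{proof}

For $0\le\pm y\le\ga/2$, define $a_\pm$ by
\begin{equation}\label{apm}
t(\mu)f(\mu)=e^{\pm i\theta}f(\mu\mp i\ga)\,\big(1+a_\pm(\mu)\big).
\end{equation}
As $x\to-\infty$, the functions $a_\pm$ are doubly exponentially small for $|y|\ge y_0$. For $|y|\le y_*$, Lemmas \ref{limit} and \ref{asym} give a real constant $\delta_0$ such that
\begin{equation}\label{layer}
a_\pm=\exp\big(\mp(J+i\delta_0)+o(1)\big),
\end{equation}
and the derivative of the error also tends to zero. In particular, the zeros of $Q$ approach the lines $y\in\pi\Z$ as $x\to-\infty$.

\subsection{The product of the Bethe equations}

\begin{proposition}\label{quant}
Let $N\to\infty$ along any sequence, with parameters converging to $(\bs,\theta)\in\mathcal S\times(\R\setminus\pi\Z)$. Then any sequence of levels which is bounded above is bounded, and each of its limit points equals $\Lambda_k(\theta+2\pi n)$ for some $n,k\in\Z$.
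\end{proposition}

\begin{proof}
Boundedness is part of Proposition \ref{local}. The set of allowed values is invariant under $\theta\to-\theta$, so it suffices to show that $\eps\in\Lambda_0(p)+\Z$.

\emph{Reductions.} If $Q$ vanishes to order $d$ at $z=0$, divide $f$ by $z^d$. This replaces $\theta$ by $\theta+2d\ga$ in the coefficients of \eqref{limTQ} and \eqref{limQ}. Since $T|_{z=0}$ is unchanged, the new angle is $\pm\theta$ modulo $2\pi$. So we may assume that $Q|_{z=0}\ne0$.

If $Q(\mu_1)=Q(\mu_1+i\ga)=0$, then by \eqref{limQ} $Q$ vanishes on $\mu_1+i\ga\Z$. This set must be finite modulo $i\pi$, and we divide $f$ by the corresponding $i\ga$-periodic polynomial in $z$. There are no such pairs of zeros for $x$ very negative, so the process stops. We may thus assume that $Q(\mu)$ and $Q(\mu+i\ga)$ have no common zero. These divisions preserve Lemma \ref{limit}, and hence Lemma \ref{asym}.

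\emph{An exact identity.} Take $x$ very negative with $J(x)+i\delta_0\in2\pi i\Z$, and take $R>|x|$. By \eqref{apm} and \eqref{layer}, $Q$ has no zero on the circle $\re\mu=x$. We regard functions on this circle as functions of $y\in[0,\pi]$. We write $[u]=u(\pi)-u(0)$, and we let $\tilde u$ be the periodic extension of $u-[u]y/\pi$. Define the bilinear form
\[
\fB(u_1,u_2)=\int_0^{\gb}u_1(y+\ga)\,du_2(y)+\int_0^\ga u_1(y)\,du_2(y+\gb)+[u_1]\big([u_2]-u_2(\gb)\big).
\]
If $u$ is extended by $u(y+\pi)=u(y)+[u]$, then $\fB(u,u)=\int_0^\pi u(y+\ga)du(y)-[u]u(0)$. Hence
\begin{equation}\label{B1}
\fB(u,u)=\int_0^\pi\tilde u(y+\ga)\,d\tilde u(y)+\Big(\frac12+\frac\ga\pi\Big)[u]^2 .
\end{equation}

Let $z_j=e^{-2\mu_j}$, $1\le j\le M$, be the zeros of $Q$ inside the circle, repeated according to multiplicity. Write $Q=e^{W}\prod_j(z-z_j)$, with $W$ holomorphic in the closed disc. Put $L=\log Q$, so that $[L]=-2\pi iM$. By \eqref{limQ}, the zeros satisfy the Bethe equations
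\[
e^{-2i\theta+\sigma(\mu_j)}\,Q(\mu_j+i\ga)/Q(\mu_j-i\ga)=-1 .
\]
Multiply them together. The polynomial factor of $Q$ contributes $(-e^{-2i\ga})^{M^2}$, so
\[
-2iM\theta-2i\ga M^2+\sum_j\big(\sigma(\mu_j)+W(\mu_j+i\ga)-W(\mu_j-i\ga)\big)\in2\pi i\Z .
\]
The function $\tilde L-W$ is a power series in $1/z$. By the residue theorem the sum over $j$ therefore equals
\[
-\frac1{2\pi i}\left(\int_0^\pi\sigma\,dL+\int_0^\pi\tilde L(y+\ga)\,d\tilde L(y)\right).
\]
With \eqref{B1} we obtain
\begin{equation}\label{B2}
\fB(L,L)+\int_0^\pi\sigma\,dL+2\pi^2M^2-4\pi M\theta\in4\pi^2\Z .
\end{equation}

\emph{Elimination of $\Phi$.} Integrate by parts, using $\Phi(y+\pi)=\Phi(y)-J(y)$ and $J(y+\ga)=-J(y)$. For any $u$ this gives
\begin{equation}\label{B3}
\fB(\Phi,u)+\fB(u,\Phi)+\int_0^\pi\sigma\,du=-\int_0^\ga\big(u(y+\gb)-u(y)\big)\,dJ-3J(0)[u].
\end{equation}
We also have $\int_0^\pi\sigma\,d\Phi=\int_0^\ga(\Phi(y+\gb)-\Phi(y))\,dJ$. Indeed, both sides vanish as $x\to+\infty$, and the $x$-derivative of each is $-\sigma\,\partial_\mu J$ at $\mu=x$. Taking $u=\Phi$ in \eqref{B3} we get
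\begin{equation}\label{B4}
\fB(\Phi,\Phi)+\int_0^\pi\sigma\,d\Phi=\tfrac32J(0)^2 .
\end{equation}
Now write $L=\Phi+\ell$ with $\ell=\log f$, and put $\Xi(y)=\ell(y+\gb)-\ell(y)+ip$. Note that $J(0)=[\ell]+2\pi iM$. Substitute \eqref{B1}, \eqref{B3} and \eqref{B4} into \eqref{B2}. The terms containing $M$ add up to $-4\pi^2M^2+4\pi M(p-\theta)$, which lies in $4\pi^2\Z$. There remains
\begin{equation}\label{B5}
\int_0^\pi\tilde\ell(y+\ga)\,d\tilde\ell(y)-\frac{\gb}{\pi}[\ell]^2-2ip\,[\ell]-\int_0^\ga\Xi\,dJ\ \in\ 4\pi^2\Z .
\end{equation}

\emph{The limit $x\to-\infty$.} Put $\varrho=e^{-\pi x/\ga}$ and $s=2\pi\varrho y/\ga$. By \eqref{layer} and the choice of $x$, we have $a_\pm(x\pm iy)\to e^{-s}$ locally uniformly in $s\ge0$. For $0\le y\le y_*$ these functions and their $s$-derivatives are $O(e^{-cs})$. So $\log(1+a_\pm)$ is a boundary layer of width $O(1/\varrho)$ and of bounded variation, whose value at $y=0$ tends to $\log2$.

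By Lemma \ref{asym} and \eqref{apm}, $\ell$ is the sum of a constant, of $-ipy/\gb$, of these two layers placed at $y=0$ and $y=\pi$, and of a term whose variation tends to zero. Hence $[\ell]\to-i\pi p/\gb$. The first integral in \eqref{B5} tends to zero, because the shift by $\ga$ separates the layers of its two factors. Finally, \eqref{apm} gives
\[
\Xi(y)=\begin{cases}\ \ \,\log t(\mu)-\log(1+a_+(\mu)),&0\le y\le\ga/2,\\
-\log t(\mu-i\ga)+\log(1+a_-(\mu-i\ga)),&\ga/2\le y\le\ga,\end{cases}
\]
where the branches are fixed by $\Xi(\ga/2)\to0$. By \eqref{encontour}, the terms in $\log t$ contribute $-4\pi^2\eps$ to the limit of $\int_0^\ga\Xi\,dJ$. Each layer contributes $-\int_0^\infty\log(1+e^{-s})ds=-\pi^2/12$. The limit of \eqref{B5} is therefore
\[
-\frac{\pi p^2}{\gb}+4\pi^2\eps+\frac{\pi^2}6\in4\pi^2\Z ,
\]
which says that $\eps\in\Lambda_0(p)+\Z$.
\end{proof}

\section{Completeness of the conformal spectrum}

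It remains to determine how many levels converge to each allowed value. We do this by continuous deformation of the parameters.

\subsection{Dependence on the angle}

As in \cite{LieSM61}, we spread the angle along the chain. We rotate the frame of spin $j$ about the $z$-axis by $\varphi_-+j\pi+(j-1)\theta/(N-1)$. The transverse boundary terms become $-h_-^\perp\sigma_1^x-h_+^\perp\sigma_N^x$, and each bond depends on $\theta$ only through the cosine and sine of $\theta/(N-1)$. In this frame $\mathcal L(\theta)$ is a smooth function of $\theta\in\R$. Its spectrum is $2\pi$-periodic and $\|\mathcal L''\|\le C$.

\begin{lemma}\label{lip}
Let $\bs$ range over a compact subset of $\mathcal S$. There is $C_2$ such that $\mathcal L+C_2\ge1$ for all $N$ and $\theta$. The first two $\theta$-derivatives of $\mathcal G=(\mathcal L+C_2)^{-1}$ are uniformly bounded in norm, and the functions $(\eps_j+C_2)^{1/2}$ are uniformly Lipschitz in $\theta$.
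\end{lemma}

\begin{proof}
Proposition \ref{quant} gives a uniform lower bound for $\mathcal L$ at $\theta\in\pi/2+2\pi\Z$. The bound on $\mathcal L''$ extends it to all $\theta$. The expectation $u(\theta)$ of $\mathcal L+C_2$ in a fixed unit vector satisfies $u\ge1$ and $|u''|\le C$, so $|u'|\le\sqrt{2Cu}$. The min-max principle gives the Lipschitz bound. The same inequality shows that $\mathcal G^{1/2}\mathcal L'\mathcal G^{1/2}$ is bounded. This bounds $\mathcal G'=-\mathcal G\mathcal L'\mathcal G$ and $\mathcal G''=2\mathcal G\mathcal L'\mathcal G\mathcal L'\mathcal G-\mathcal G\mathcal L''\mathcal G$.
\end{proof}

\begin{lemma}\label{discrete}
Given a compact subset of $\mathcal S$ and $\mathcal E\in\R$, there is $p_{\max}$ such that all levels below $\mathcal E$ lie within $o(1)$ of the discrete set
\[
\{\Lambda_k(\theta+2\pi n):\ k,n\in\Z,\ |\theta+2\pi n|\le p_{\max}\}
\]
as $N\to\infty$, uniformly in $\bs$ and $\theta$.
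\end{lemma}

\begin{proof}
Consider a sequence with convergent parameters and levels $\eps_{j_N}\le\mathcal E$. By Lemma \ref{lip}, the periodic functions $\theta\mapsto\eps_{j_N}$ converge uniformly along a subsequence. The Lipschitz constant of the limit $\eps(\theta)$ is bounded in terms of $\mathcal E$ and the compact set. By Proposition \ref{quant}, the countably many sets $\{\theta:\eps(\theta)=\Lambda_k(\theta+2\pi n)\}$ cover $\R\setminus\pi\Z$. So all but countably many $\theta$ are non-isolated points of one of these sets. At such a point the slope $(\theta+2\pi n)/2\pi\gb$ is bounded by the Lipschitz constant. This determines $p_{\max}$, and the conclusion extends to every $\theta$ by continuity.
\end{proof}

\subsection{Multiplicities}

Call $p\in\R$ \emph{generic} for $\ga$ if $n(p+\pi n)/\gb\notin\Z$ for all integers $n\ne0$. This excludes countably many $p$. It means that $\Lambda_k(p)\ne\Lambda_{k'}(p+2\pi n)$ whenever $n\neq0$. For generic $p$, let $d_N(k;\bs,p)$ be the number of eigenvalues of $\mathcal L(p)$ in a small fixed interval around $\Lambda_k(p)$. By Lemma \ref{discrete}, any two sufficiently small intervals give the same number for large $N$. Let $\Par(k)$ be the number of partitions of $k$, with $\Par(0)=1$ and $\Par(k)=0$ for $k<0$.

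\begin{proposition}\label{mult}
For every $\bs\in\mathcal S$, $k\in\Z$ and generic $p$, we have $d_N(k;\bs,p)=\Par(k)$ for all large $N$.
\end{proposition}

\begin{proof}
Every equality between the numbers $d_N$ below is meant for large $N$.

\emph{Step 1: local constancy.} On a small connected neighbourhood of a generic point $(\bs,p)$, the other values allowed by Lemma \ref{discrete} stay at a distance larger than some $2\delta$ from $\Lambda_k(p)$. For large $N$ no level reaches $\Lambda_k(p)\pm\delta$ on this neighbourhood. So the number of levels between these two values is constant there.

\emph{Step 2: crossings.} Fix $\bs$ and any $p_0\in\R$. Finitely many of the parabolas of Lemma \ref{discrete} pass through $(p_0,\Lambda_k(p_0))$, and their slopes are distinct. Let $g_0=(\Lambda_k(p_0)+C_2)^{-1}$. In terms of $\mathcal G$ these parabolas become curves $g_0+us_i+O(u^2)$, where $u=p-p_0$ and the $s_i$ are distinct.

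The spectrum of $\mathcal G(p_0)$ consists of a cluster within $o(1)$ of $g_0$, and of a part at a distance bounded below. Let $\upsilon_1,\upsilon_2,\dots$ be the eigenvalues of the compression of $\mathcal G'(p_0)$ to the spectral subspace of the cluster. By first order perturbation theory and Lemma \ref{lip}, the eigenvalues of $\mathcal G(p_0+u)$ near $g_0$ are $g_0+u\upsilon_j+O(u^2)+o(1)$. The errors do not depend on the dimension of the cluster.

So for small fixed $u\neq0$ and large $N$, the number of eigenvalues on the $i$-th curve is the number of $\upsilon_j$ that are closer to $s_i$ than to the other slopes. This number does not depend on $u$ or on its sign. Hence $d_N(k;\bs,p)$ is the same for all generic $p$ near $p_0$, and therefore for all generic $p$. By Step 1 and the connectedness of $\mathcal S$, it is also independent of $\bs$. We denote it by $d_N(k)$.

\emph{Step 3: the free fermion point.} Take $\ga=\pi/2$, $h_\pm^\perp=1$, $h_\pm^z=0$ and $\theta=0$. Then \eqref{constants} gives $e_b=-4/\pi$, $e_s=1-4/\pi$ and $v_F=4$. Following \cite{BilW99}, add two spins and consider
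\[
\widetilde H=-\sigma_0^x\sigma_1^x-\sum_{j=1}^{N-1}(\sigma_j^x\sigma_{j+1}^x+\sigma_j^y\sigma_{j+1}^y)-\sigma_N^x\sigma_{N+1}^x .
\]
Its sector $\sigma_0^x\sigma_{N+1}^x=1$ consists of two copies of $H$. The Jordan--Wigner transformation turns $\widetilde H$ into two uniform open Majorana chains, plus two uncoupled Majorana operators which account for the doubling. The lengths of the chains are $(N+1,N+1)$ for odd $N$ and $(N+2,N)$ for even $N$. A chain of even length $n$ has one-particle energies $4\sin\frac{\pi r}{n+1}$, with $r=\frac12,\frac32,\dots,\frac{n-1}2$. Its vacuum energy is
\[
1-\Big(\sin\frac{\pi}{2(n+1)}\Big)^{-1}=1-\frac{2(n+1)}\pi-\frac\pi{12(n+1)}+O(n^{-3}).
\]
The total vacuum energy is thus $Ne_b+2e_s-\pi v_F/24N+O(N^{-2})$.

Up to sign, $\sigma_0^x\sigma^x_{N+1}$ is the total fermion parity of the two chains. The vacuum lies in the sector of $H$. Indeed, in the $\sigma^z$ basis the entries of $H$ are minus the moduli of those in the other sector, so its lowest energy is not larger. The limiting levels therefore have the generating function
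\[
\frac{\mathsf q^{-1/24}}2\Big(\prod_{r}(1+\mathsf q^{r})^2+\prod_{r}(1-\mathsf q^{r})^2\Big)
=\mathsf q^{-1/24}\sum_{n\in\Z}\mathsf q^{2n^2}\sum_{k\ge0}\Par(k)\,\mathsf q^k ,
\]
where $r$ runs over the positive half-integers and we used Jacobi's triple product.

By Lemma \ref{lip}, the number of levels near $k-1/24$ is the same for a small $\theta$ as for $\theta=0$. Choose this $\theta$ with all $\theta+2\pi n$ generic. As $\Lambda_k(2\pi n)=2n^2+k-1/24$, we get
\[
\sum_nd_N(k-2n^2)=\sum_n\Par(k-2n^2)\qquad\text{for every }k .
\]
Since $\mathcal L$ is bounded below, $d_N(k)=0$ for very negative $k$. Induction on $k$ gives $d_N(k)=\Par(k)$.
\end{proof}

\subsection{The low-energy spectrum}

\begin{theorem}\label{main}
Let $\eps_0^\infty\le\eps_1^\infty\le\cdots$ list the numbers
\[
\frac{(\theta+2\pi n)^2}{4\pi(\pi-\ga)}+k-\frac1{24},\qquad n\in\Z,\quad k\in\Z_{\ge0},
\]
with each pair $(n,k)$ counted $\Par(k)$ times. Let $E_0\le E_1\le\cdots$ be the eigenvalues of \eqref{H} with $\Delta=\cos\ga$, repeated according to multiplicity. Then for every fixed $j$, as $N\to\infty$,
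\[
E_j=Ne_b+e_s(\bh_-)+e_s(\bh_+)+\frac{\pi v_F}N\big(\eps_j^\infty+o(1)\big).
\]
The error is uniform for $\theta\in\R$ and for $(\ga,h_\pm^\perp,h_\pm^z)$ in compact subsets of $(0,\pi)\times(0,\infty)^2\times\R^2$.
\end{theorem}

\begin{proof}
Let $\bs_N\to\bs$. Suppose first that $\theta$ is fixed and that all $\theta+2\pi n$ are generic for the limit of $\ga$. By Lemma \ref{discrete}, the levels below any fixed bound accumulate only at finitely many of the values $\Lambda_k(\theta+2\pi n)$. By Proposition \ref{mult} and its Step 1, exactly $\Par(k)$ levels converge to each such value. So $\eps_j\to\eps_j^\infty$. These angles are dense, and Lemma \ref{lip} makes the convergence uniform in $\theta$. Since $\bs_N$ was an arbitrary convergent sequence, the convergence is also locally uniform in $\bs$.
\end{proof}

\begin{corollary}\label{cor}
Let $0<\ga<\pi$. For all $\bh_\pm\in\R^3$,
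\[
\lim_{N\to\infty}(E_0-Ne_b)=e_s(\bh_-)+e_s(\bh_+).
\]
If $h_\pm^\perp>0$ and $\theta$ is represented in $[-\pi,\pi]$, then
\begin{align}
E_0&=Ne_b+e_s(\bh_-)+e_s(\bh_+)-\frac{\pi v_F}{24N}\Big(1-\frac{6\,\theta^2}{\pi(\pi-\ga)}\Big)+o(N^{-1}),\label{casimir}\\
E_1-E_0&=\frac{\pi v_F}N\,\min\Big(1,\frac{\pi-|\theta|}{\pi-\ga}\Big)+o(N^{-1}).\label{gap}
\end{align}
\end{corollary}

\begin{proof}
Formulas \eqref{casimir} and \eqref{gap} follow from the cases $j=0,1$ of the theorem. The first claim extends to $h_\pm^\perp=0$ because $E_0$ is $1$-Lipschitz in each field and $e_s$ is continuous on $\R^3$.
\end{proof}

\section{Comparison with earlier predictions}

The generating function of the limiting levels is
\[
\sum_j\mathsf q^{\eps_j^\infty}=\frac{\mathsf q^{-1/24}}{\prod_{k\ge1}(1-\mathsf q^k)}\;\sum_{n\in\Z}\mathsf q^{(\theta+2\pi n)^2/4\pi(\pi-\ga)} .
\]
This is the annulus partition function of the compact free boson, of central charge one, with two Neumann boundaries on which the dual field differs by the angle $\theta$. It does not involve $h_\pm^\perp$ or $h_\pm^z$. At the level of the spectrum, this proves the prediction of \cite{Aff98} that a transverse field of any strength leads to the Neumann fixed point. For $\theta=0$ the primary states $n=\pm1$ have dimension $\pi/(\pi-\ga)$, which is the dimension found there for the irrelevant boundary cosine operator.

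The bracket in \eqref{casimir} agrees with the effective central charge obtained in \cite[Eq.~(2.34)]{AhnN04}. That computation concerns even $N$, fields obeying two real constraints, and a region of parameters in which the ground state roots were found numerically to be real. Corollary \ref{cor} shows that the formula needs none of these restrictions. It also proves that the surface energy is a sum of two one-boundary terms, as argued in \cite{AhnN04,QiaCYSW21}.

\section*{Conclusion and outlook}

We have determined the energies of all low-lying states of the critical open XXZ chain with generic boundary fields, up to $o(1/N)$. The integrable input was small: the unitarity of the $R$-matrix and the functional relations that underlie the separation of variables. The inhomogeneous term of the scalar Baxter equation was replaced by a matrix of bounded degree, and at the conformal scale only its eigenvalues $e^{\pm i\theta}$ at infinity remain.

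The proof uses compactness and gives no rate of convergence. It does not cover the isotropic point. When a transverse field vanishes it gives the surface energy but not the spectrum at order $1/N$. A natural next problem is the crossover regime in which $h^\perp_\pm$ tends to zero as a power of $N$, so that the zeros of $g$ enter the scaling region. The spectrum of the boundary sine-Gordon model \cite{GhoZ94} is expected to appear there.

\begin{thebibliography}{99}

\bibitem{Aff98} I.~Affleck. Edge magnetic field in the xxz spin-1/2 chain. \emph{J. Phys. A} 31 (1998) 2761.

\bibitem{AhnN04} C.~Ahn and R.~I. Nepomechie. Finite size effects in the XXZ and sine-Gordon models with two boundaries. \emph{Nucl. Phys. B} 676 (2004) 637. arXiv:hep-th/0309261.

\bibitem{AlcBBBQ87} F.~C. Alcaraz, M.~N. Barber, M.~T. Batchelor, R.~J. Baxter and G.~R.~W. Quispel. Surface exponents of the quantum XXZ, Ashkin--Teller and Potts models. \emph{J. Phys. A} 20 (1987) 6397.

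\bibitem{AveDHLM26} E.~Averous, H.~Duminil-Copin, T.~He, P.~Lammers and I.~Manolescu. Conformal invariance of the six-vertex model's height function. arXiv:2610.07454.

\bibitem{BazLZ97} V.~V. Bazhanov, S.~L. Lukyanov and A.~B. Zamolodchikov. Integrable structure of conformal field theory II. Q-operator and DDV equation. \emph{Commun. Math. Phys.} 190 (1997) 247.

\bibitem{Bil00} U.~Bilstein. The XX model with boundaries: II. Finite-size scaling and partition functions. \emph{J. Phys. A} 33 (2000) 4437.

\bibitem{BilW99} U.~Bilstein and B.~Wehefritz. The XX-model with boundaries: Part I. Diagonalization of the finite chain. \emph{J. Phys. A} 32 (1999) 191.

\bibitem{Bor04} A.~Borodin. Isomonodromy transformations of linear systems of difference equations. \emph{Ann. of Math.} 160 (2004) 1141.

\bibitem{CaoLSW03} J.~Cao, H.-Q. Lin, K.-J. Shi and Y.~Wang. Exact solution of XXZ spin chain with unparallel boundary fields. \emph{Nucl. Phys. B} 663 (2003) 487.

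\bibitem{CaoYSW13} J.~Cao, W.-L. Yang, K.~Shi and Y.~Wang. Off-diagonal Bethe ansatz solutions of the anisotropic spin-1/2 chains with arbitrary boundary fields. \emph{Nucl. Phys. B} 877 (2013) 152.

\bibitem{DesV97} C.~Destri and H.~J. de Vega. Non-linear integral equation and excited-states scaling functions in the sine-Gordon model. \emph{Nucl. Phys. B} 504 (1997) 621.

\bibitem{deVG93} H.~J. de Vega and A.~Gonz\'alez-Ruiz. Boundary K-matrices for the six vertex and the $n(2n-1)$ $A_{n-1}$ vertex models. \emph{J. Phys. A} 26 (1993) L519.

\bibitem{DumKKMT22} H.~Duminil-Copin, K.~K. Kozlowski, D.~Krachun, I.~Manolescu and T.~Tikhonovskaia. On the six-vertex model's free energy. \emph{Commun. Math. Phys.} 395 (2022) 1383.

\bibitem{DumKLM26} H.~Duminil-Copin, K.~K. Kozlowski, P.~Lammers and I.~Manolescu. Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$. arXiv:2603.06268.

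\bibitem{FalKN14} S.~Faldella, N.~Kitanine and G.~Niccoli. The complete spectrum and scalar products for the open spin-1/2 XXZ quantum chains with non-diagonal boundary terms. \emph{J. Stat. Mech.} (2014) P01011.

\bibitem{FraSW08} H.~Frahm, A.~Seel and T.~Wirth. Separation of variables in the open XXX chain. \emph{Nucl. Phys. B} 802 (2008) 351.

\bibitem{GhoZ94} S.~Ghoshal and A.~B. Zamolodchikov. Boundary S matrix and boundary state in two-dimensional integrable quantum field theory. \emph{Int. J. Mod. Phys. A} 9 (1994) 3841.

\bibitem{HamQB87} C.~J. Hamer, G.~R.~W. Quispel and M.~T. Batchelor. Conformal anomaly and surface energy for Potts and Ashkin--Teller quantum chains. \emph{J. Phys. A} 20 (1987) 5677.

\bibitem{HsiS99} P.-F. Hsieh and Y.~Sibuya. \emph{Basic Theory of Ordinary Differential Equations}. Springer, 1999.

\bibitem{KitMN14} N.~Kitanine, J.-M. Maillet and G.~Niccoli. Open spin chains with generic integrable boundaries: Baxter equation and Bethe ansatz completeness from SOV. \emph{J. Stat. Mech.} (2014) P05015. arXiv:1401.4901.

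\bibitem{KluBP91} A.~Kl\"umper, M.~T. Batchelor and P.~A. Pearce. Central charges of the 6- and 19-vertex models with twisted boundary conditions. \emph{J. Phys. A} 24 (1991) 3111.

\bibitem{Koz18} K.~K. Kozlowski. On condensation properties of Bethe roots associated with the XXZ chain. \emph{Commun. Math. Phys.} 357 (2018) 1009.

\bibitem{LazP14} A.~Lazarescu and V.~Pasquier. Bethe Ansatz and Q-operator for the open ASEP. \emph{J. Phys. A} 47 (2014) 295202.

\bibitem{LiCYSW14} Y.-Y. Li, J.~Cao, W.-L. Yang, K.~Shi and Y.~Wang. Thermodynamic limit and surface energy of the XXZ spin chain with arbitrary boundary fields. \emph{Nucl. Phys. B} 884 (2014) 17.

\bibitem{LieSM61} E.~Lieb, T.~Schultz and D.~Mattis. Two soluble models of an antiferromagnetic chain. \emph{Ann. Phys.} 16 (1961) 407.

\bibitem{MurNS07} R.~Murgan, R.~I. Nepomechie and C.~Shi. Boundary energy of the general open XXZ chain at roots of unity. \emph{JHEP} 01 (2007) 038.

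\bibitem{Nep04} R.~I. Nepomechie. Bethe ansatz solution of the open XXZ chain with nondiagonal boundary terms. \emph{J. Phys. A} 37 (2004) 433.

\bibitem{Nic12} G.~Niccoli. Non-diagonal open spin-1/2 XXZ quantum chains by separation of variables: complete spectrum and matrix elements of some quasi-local operators. \emph{J. Stat. Mech.} (2012) P10025.

\bibitem{OAI26} OpenAI. The Gaussian free field limit of the balanced six-vertex model with variance multiplier $1/\arcsin(c/2)$. Preprint (2026), github.com/openai/math.

\bibitem{PozR18} B.~Pozsgay and O.~R\'akos. Exact boundary free energy of the open XXZ chain with arbitrary boundary conditions. arXiv:1804.09992.

\bibitem{QiaCYSW21} Y.~Qiao, J.~Cao, W.-L. Yang, K.~Shi and Y.~Wang. Exact surface energy and helical spinons in the XXZ spin chain with arbitrary non-diagonal boundary fields. arXiv:2102.02643.

\bibitem{QiaSCYW26} Y.~Qiao, P.~Sun, J.~Cao, W.-L. Yang and Y.~Wang. Explicit boundary-entropy deficits in the XX spin chain with arbitrary boundary fields. arXiv:2611.00946.

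\bibitem{Rai13} E.~M. Rains. Generalized Hitchin systems on rational surfaces. arXiv:1307.4033.

\bibitem{Skl88} E.~K. Sklyanin. Boundary conditions for integrable quantum systems. \emph{J. Phys. A} 21 (1988) 2375.

\bibitem{Str79} Yu.~G. Stroganov. A new calculation method for partition functions in some lattice models. \emph{Phys. Lett. A} 74 (1979) 116.

\bibitem{ZakF71} V.~E. Zakharov and L.~D. Faddeev. Korteweg--de Vries equation: a completely integrable Hamiltonian system. \emph{Funct. Anal. Appl.} 5 (1971) 280.

\end{thebibliography}
\end{document}
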